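\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}

\title{Note on the Failure of the Comparison Principle for Uniformly Elliptic
and Path-Dependent PDE with H\"older Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a uniformly elliptic generator $G(x,X)$, H\"older continuous in
$x$ with exponent $1/3$, for which the comparison principle for viscosity
solutions is false. The Dirichlet problem for $G(x,D^2u)=0$ in a ball, with
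suitable smooth boundary values, has two different viscosity solutions. So does
the corresponding parabolic path-dependent PDE, on every time interval.
\end{abstract}

\section{Introduction}

A martingale under a nonlinear expectation is a functional of paths. In
[Peng2012] it was proposed to identify such a functional as the viscosity
solution of a path-dependent PDE (PPDE)
\[
D_tu(\omega_t)+G(\omega_t,u(\omega_t),D_xu(\omega_t),D^2_{xx}u(\omega_t))=0,
\]
with the derivatives of [Dupire2009]. This identification rests on the
comparison principle. For smooth solutions, Peng's comparison theorem uses only
the monotonicity of $G$, and no regularity with respect to the path. For
viscosity solutions of 2nd order equations, his generator does not depend on the
path. So one wants to know how much regularity of $G$ is really needed.

Many comparison theorems for PPDE have been obtained since then, for several
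notions of solution, see [EKTZ2014], [ETZ2016], [RTZ2017], [BLT2023],
[Zhou2023] and [TZ2024]. They restrict the way in which the path enters the 2nd
order term, typically by a Lipschitz-type structure condition or by a modulus of
continuity which is uniform in the Hessian. One may hope that nondegeneracy
makes such restrictions unnecessary. For linear state-dependent equations this
is so: continuous and uniformly elliptic coefficients are enough ([SV1979]).

For nonlinear equations the question arises already for $G(x,D^2u)=0$, where it
is a basic problem of the theory of viscosity solutions. Let $G$ be uniformly
elliptic, with
\[
|G(x,X)-G(x',X)|\le C|x-x'|^{\alpha}|X|.
\]
Comparison holds if $G$ does not depend on $x$ ([Jensen1988]), and more
generally if $\alpha>1/2$ ([IL1990]). For Isaacs equations it holds for $\alpha$
slightly below $1/2$, by an amount depending on the ellipticity ([Krylov2014]).
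If $G$ is convex in $X$, every $\alpha>0$ is allowed, by the regularity theory
of [Caffarelli1989]. In the other direction, uniqueness can fail for linear
equations with discontinuous coefficients ([Nadirashvili1997]). As far as we
know, it has remained open whether uniform ellipticity together with
continuity, or with H\"older continuity of arbitrary exponent, implies
uniqueness.

In this note we show that it does not. We give a counterexample with
$\alpha=1/3$, for the elliptic equation and for the PPDE (Theorem \ref{main}).

The example comes from two functions. The first one, $u$, solves a uniformly
elliptic equation \emph{without} $x$-dependence, and its Hessian blows up along
a rough Lipschitz graph $\Sigma$. The second one, $W$, has an interior minimum
although it is uniformly nonconvex outside $\Sigma$. Its Hessian blows up much
more slowly than that of $u$. Therefore a H\"older continuous change of the
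generator turns a function of the form $u+c_0W$ into a strict supersolution,
while $u$ remains a solution.

The main difficulty is to construct $u$. We start from the method of
Nadirashvili and Vl\u{a}du\c{t} ([NV2008], [NV2011], [NTV2014]). It takes a
cubic form divided by a power of $|z|$, proves that all differences of its
Hessians are uniformly indefinite, and then reads off an equation. Cubic forms
built on Clifford systems, like ours, are also discussed in [NTV2014]. These
solutions are singular at a point or, after adding variables, on a subspace. To
bend the subspace at all scales, we add small quadratic forms which serve as
``labels'' of the position along it. The labels are modelled on the Smale
solenoid and on the embeddings of [Assouad1983].

The note is organized as follows. Notations are fixed in Section 2 and the main
theorem is stated in Section 3. Section 4 contains the algebraic inequality on
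which the construction rests. The graph and its labels are defined in Section
5, the function $u$ in Section 6, and the function $W$ in Section 7. In Section
8 we define the generator, prove the theorem, and say what remains open.

\section{Notations}

We write $\Sy(d)$ for the symmetric $d\times d$ matrices, $|X|$ for the operator
norm, and $\lambda_{\max}(X)$, $\lambda_{\min}(X)$ for the extreme eigenvalues.
The open ball of center $x$ and radius $r$ is $B(x,r)$, and $B_r=B(0,r)$. For
$z\neq0$ we put $\hat z=z/|z|$. Given $\mu\ge1$, the Pucci operators are
\[
\mathcal P^+(X)=\mu\tr X^+-\tr X^-,\qquad \mathcal P^-(X)=\tr X^+-\mu\tr X^-.
\]

For paths we follow [Dupire2009] and [Peng2012]. Let $T>0$ and let
$Q\subset\R^d$ be a ball. The symbol $\omega_t$ denotes a right continuous path
on $[0,t]$, and $\omega(t)$ its terminal value. The set $\Lambda_{\bar Q}$
consists of the paths with $t\le T$ which stay in $Q$ before time $t$ and end in
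$\bar Q$. Those with $t=T$ or $\omega(t)\in\partial Q$ form
$\Lambda_{\partial Q}$, and the others form $\Lambda_Q$. The path
$(\omega_t^x)_{t,h}$ is obtained by moving the terminal value of $\omega_t$ to
$\omega(t)+x$ and keeping it there until time $t+h$.

\section{Viscosity solutions and the main theorem}

We consider the elliptic equation
\begin{equation}\label{E}
G(x,D^2u(x))=0,\qquad x\in Q,
\end{equation}
and the path-dependent equation
\begin{equation}\label{P}
D_tU(\omega_t)+G(\omega(t),D^2_{xx}U(\omega_t))=0,\qquad \omega_t\in\Lambda_Q,
\end{equation}
under the following assumptions on $G:\bar Q\times\Sy(d)\to\R$.

\begin{description}
\item[(H1)] $G(x,0)=0$, and there is $\nu\ge1$ such that
\[
\nu^{-1}\tr Y\le G(x,X+Y)-G(x,X)\le\nu\tr Y\quad\text{whenever }Y\ge0.
\]
\item[(H2)] There are $\alpha\in(0,1]$ and $C>0$ such that
\[
|G(x,X)-G(x',X)|\le C|x-x'|^\alpha|X|.
\]
\end{description}

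Viscosity solutions of (\ref{E}) are understood as in [CIL1992]. With our sign
convention, $v$ is a supersolution if $G(x,D^2\varphi(x))\le0$ whenever a $C^2$
function $\varphi$ touches $v$ from below at $x$. For (\ref{P}) we use the jets
of [Peng2012].

\begin{definition}
A functional $U$ on $\Lambda_{\bar Q}$ is a viscosity subsolution of (\ref{P})
if $a+G(\omega(t),X)\ge0$ whenever $\omega_t\in\Lambda_Q$ and, as $h\downarrow0$
and $x\to0$,
\[
U((\omega_t^x)_{t,h})\le U(\omega_t)+ah+\ip px+\tfrac12\ip{Xx}x+o(h+|x|^2).
\]
For a supersolution both inequalities are reversed.
\end{definition}

All our functionals have the form $U(\omega_t)=\bar U(t,\omega(t))$ with
$\bar U\in C([0,T]\times\bar Q)$. Hence they also have the semicontinuity
required in [Peng2012].

\begin{lemma}\label{state}
If such a $\bar U$ is a viscosity subsolution (resp.\ supersolution) of
$\partial_t\bar U+G(x,D^2\bar U)=0$ in $(0,T)\times Q$ in the usual sense, then
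$U$ is a viscosity subsolution (resp.\ supersolution) of (\ref{P}).
\end{lemma}

\begin{proof}
Take $(a,p,X)$ as in the definition, and $\eta>0$. The function
\[
\bar U(t+h,\omega(t)+x)-(a+\eta)h-\ip px-\tfrac12\ip{(X+\eta I)x}x
\]
has a strict local maximum at the origin relative to $\{h\ge0\}$. After
subtracting $\eta'/h$, it has local maxima $(h',x')$ with $h'>0$, and these tend
to the origin as $\eta'\downarrow0$. At such a point
$a+\eta+G(\omega(t)+x',X+\eta I)\ge\eta'/h'^2>0$. Let $\eta'\downarrow0$ and
then $\eta\downarrow0$. Supersolutions are treated in the same way.
\end{proof}

\begin{theorem}\label{main}
There are a dimension $d$, a ball $Q\subset\R^d$ centered at $0$, and a
generator $G$ satisfying \textbf{(H1)} and \textbf{(H2)} with $\alpha=1/3$, for
which the following holds.

(i) Equation (\ref{E}) has a viscosity solution $u\in C(\bar Q)$ and a viscosity
supersolution $v\in C(\bar Q)$ such that $u<v$ on $\partial Q$ and $u(0)>v(0)$.
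Moreover $v$ is strict: $G(x,D^2v)\le-c_0<0$ in the viscosity sense.

(ii) For some $\Phi\in C^\infty(\R^d)$, equation (\ref{E}) has two different
viscosity solutions in $C(\bar Q)$ which equal $\Phi$ on $\partial Q$.

(iii) For every $T>0$ there is $\Phi\in C^\infty(\R^d)$ such that (\ref{P}) has
two different viscosity solutions which equal $\Phi(\omega(t))$ on
$\Lambda_{\partial Q}$. In particular the comparison principle fails for
(\ref{P}).
\end{theorem}

Throughout the construction we use the numbers
\[
\delta=1.55,\quad\varepsilon=\delta-1,\quad\beta=0.05,\quad\sigma=0.04,\quad
J=20,\quad L=75,
\]
\[
l_0=10^5,\quad l=(2L+1)l_0,\quad n=4+8l,\quad d=(J+1)n.
\]
They satisfy
\begin{equation}\label{numbers}
\varepsilon-\beta=\tfrac12,\qquad \beta(J+1)>1,\qquad \sigma L=3,\qquad
\dim\Sy(l_0)\ge(2J+1)n.
\end{equation}

\section{An inequality for a cubic form}

Identify $\R^4$ with the quaternions $\mathbb H$. On $\R^8=\mathbb H^2$ define
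the symmetric operators
\[
A_0(p,q)=(p,-q),\qquad A(\xi)(p,q)=(\bar\xi q,\xi p),\quad\xi\in\R^4.
\]
We let $A(\xi)$ act on $\R^{8l}=\R^8\otimes\R^l$ through the first factor. For
$B\in\Sy(l)$ we put $\tilde B=A_0\otimes B$. Then
\[
A(\xi)A(\xi')+A(\xi')A(\xi)=2\ip\xi{\xi'}I,\qquad
A(\xi)\tilde B+\tilde BA(\xi)=0,
\]
and consequently
\begin{equation}\label{pyth}
|A(\xi)+\tilde B|^2=|\xi|^2+|B|^2.
\end{equation}
For $z=(\xi,y)\in\R^4\times\R^{8l}=\R^n$ we set
\[
\Pi(z)=\tfrac12\ip{A(\xi)y}y,\qquad \phi(z)=\Pi(z)/|z|^2,\qquad\phi(0)=0.
\]
The matrix $D^2\Pi(z)$ is linear in $z$. The function $\phi$ is Lipschitz, and
$D\phi$ is homogeneous of degree zero.

\begin{lemma}\label{cubic}
Let $\dot z=(\dot\xi,\dot y)\in\R^n$. Let $B=\bigoplus_iB_i\in\Sy(l)$ be block
diagonal and $B'=\bigoplus_i\theta_iB_i$, with $\theta_i\in[0,1+\sigma]$. Let
$\lambda$ be the third largest eigenvalue, counted with multiplicity, of the
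quadratic form
\[
\mathcal Q(v)=\ip{D^2\Pi(\dot z)v}v+\ip{\tilde Bv_y}{v_y},\qquad
v=(v_\xi,v_y)\in\R^n.
\]
Then $|\dot z|+|B|\le3\lambda$, and for every unit vector $z=(\xi,y)$,
\begin{equation}\label{key}
\delta\ip{D\phi(z)}{\dot z}+\tfrac12\ip{(\delta\tilde B-\tilde B')y}y
\le0.99\,\lambda.
\end{equation}
\end{lemma}

\begin{proof}
Put $S=A(\dot\xi)+\tilde B$, so that
$\mathcal Q(v)=\ip{Sv_y}{v_y}+2\ip{A(v_\xi)\dot y}{v_y}$. Let $f$ be an
eigenvector of $B$ with eigenvalue $\pm|B|$. On $\R^8\otimes f$ the operator $S$
has trace zero and square $|S|^2I$. So $|S|$ is an eigenvalue of $S$ of
multiplicity at least four, and
\[
\lambda\ge|S|\ge|\dot\xi|.
\]
Next take $(t,w)\in\R\times\R^{8l}$, not zero. The vectors $v=(te,A(e)w)$ with
$e\perp\dot\xi$ form a subspace of dimension at least three. Since $A(e)$
anticommutes with $S$, they satisfy
\[
|v|^2=|e|^2(t^2+|w|^2),\qquad
\mathcal Q(v)=|e|^2\big(2t\ip w{\dot y}-\ip{Sw}w\big).
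\]
By the min-max principle,
\begin{equation}\label{test}
2t\ip w{\dot y}\le\lambda(t^2+|w|^2)+\ip{Sw}w.
\end{equation}
Taking $t=\sqrt2$ and unit vectors $w$ gives $|\dot y|\le\sqrt2\lambda$. With
(\ref{pyth}) we get $|\dot z|+|B|\le2\sqrt2\lambda\le3\lambda$.

Now write $\xi=|\xi|e_0$ with $|e_0|=1$, and put
\[
E=A(e_0),\qquad a=\ip{Ey}y,\qquad p=\ip{e_0}{\dot\xi},\qquad w=Ey-ay.
\]
Differentiating $\phi$, we find
\[
R:=\ip{D\phi(z)}{\dot z}+\tfrac12\ip{\tilde By}y
=\tfrac12\ip{Sy}y+|\xi|\ip w{\dot y}-ap|\xi|^2.
\]
From $E^2=I$, $ES+SE=2pI$ and $|\xi|^2+|y|^2=1$ we obtain
\[
|w|^2=|y|^2-2a^2+a^2|y|^2,\qquad \ip{Sw}w=2ap|\xi|^2-(1-a^2)\ip{Sy}y.
\]
As $\ip{Sy}y\le\lambda|y|^2$, it follows that
\[
\lambda|w|^2+\ip{Sw}w\le\lambda|y|^2-\ip{Sy}y+2ap|\xi|^2-2\lambda a^2|\xi|^2.
\]
We use (\ref{test}) with $t=\frac54|\xi|$. Since $|p|\le\lambda$ and
$\frac15|a|-\frac45a^2\le\frac1{80}$, this gives
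\begin{align*}
R&\le\tfrac1{10}\ip{Sy}y+\tfrac25\lambda|y|^2
+\big(\tfrac58\lambda-\tfrac15ap-\tfrac45\lambda a^2\big)|\xi|^2\\
&\le\tfrac1{10}\ip{Sy}y+\lambda\big(\tfrac25|y|^2+\tfrac{51}{80}|\xi|^2\big).
\end{align*}
The left side of (\ref{key}) equals $\delta R-\frac12\ip{\tilde B'y}y$. We have
$\delta/5=0.31$ and $|0.31-\theta_i|\le0.73$. So (\ref{pyth}) gives
$|\frac\delta5S-\tilde B'|\le0.73|S|\le0.73\lambda$. The left side of
(\ref{key}) is therefore at most
\[
\lambda\Big(\tfrac{51}{80}\delta|\xi|^2+\big(\tfrac25\delta+0.365\big)|y|^2\Big)
=\lambda\big(0.988125|\xi|^2+0.985|y|^2\big)\le0.99\,\lambda.
\]
\end{proof}

\section{A Lipschitz graph and its labels}

Let $m$ be a large integer and $N=m^{J+1}$. In Sections 5--7, constants $C$ do
not depend on $N$, while constants $C_N$ may. Neither depends on the small
parameter $\kappa$ introduced below. We write the points of $\R^d$ as $x=(s,z)$,
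with $s=(s_1,\dots,s_n)\in(\R^J)^n$ and $z\in\R^n$.

Put $I=(-\frac12,\frac12)^J$ and
\[
\mathcal A=2\Z^J\cap[-N/4,N/4]^J,\qquad
Z=\Big\{\sum_{i=0}^kN^ia_i:\ k\ge0,\ a_i\in\mathcal A\Big\}.
\]
Then $Z=NZ+\mathcal A$, and this representation is unique. For
$f\in C_c^\infty(I)$ we set
\[
[f]=\sum_{p\in Z}f(\cdot-p).
\]

Fix a bijection from $(\Z/m\Z)^J$ onto
$\{i\,m^{-J}:i\in\Z,\ -m^J/2<i\le m^J/2\}$ which sends $0$ to $0$. For
$a\in\mathcal A$, let $h_a$ be the image of the class of $a/2$. The closed cubes
$I_a=(a+\bar I)/N$, $a\in\mathcal A$, are disjoint and lie in $[-0.3,0.3]^J$. We
choose $\Gamma\in C_c^\infty(I)$ equal to $h_a$ near each $I_a$, and define
\[
g_j(s)=N^{-j}\big([\Gamma](N^js_i)\big)_{i\le n},\qquad g=\sum_{j\in\Z}g_j,
\qquad\Sigma=\{(s,g(s))\}\subset\R^d.
\]
On a bounded set the terms with very negative $j$ vanish, because $h_0=0$.

\begin{lemma}\label{graph}
(i) At each point of $\R^J$, at most one of the functions
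$[\Gamma](N^j\cdot)$, $j\in\Z$, has nonzero gradient. In particular $g$ is
Lipschitz.

(ii) Put $h=\sqrt d\,m^{-J}$. There is a finite set $\mathcal N\subset B_{1/4}$
such that every point of $\bar B_{1/8}$ is within distance $h$ of $\mathcal N$,
and $\Sigma$ contains $0$ and all the finite sums
$\sum_{i=1}^kN^{1-i}\mathbf a_i$ with $\mathbf a_i\in\mathcal N$.
\end{lemma}

\begin{proof}
(i) Let $t\in\R^J$. If the gradient of level $j$ is nonzero at $t$, then
$N^jt\in p+I$ for some $p=Np'+a\in Z$. Then $N^{j-1}t\in p'+I_a\subset p'+I$,
and $[\Gamma]$ is constant near this point. By induction the gradients of all
levels below $j$ vanish at $t$.

(ii) Let $t=\sum_{i=1}^kN^{-i}a_i$ with $a_i\in\mathcal A$, and put $a_i=0$ for
all other $i\in\Z$. Then $N^jt\in Z+I_{a_{j+1}}$ for every $j$. Therefore
\[
\sum_jN^{-j}[\Gamma](N^jt)=\sum_{i=1}^kN^{1-i}h_{a_i}.
\]
Let $\mathcal N_1=\{(a/N,h_a):a\in\mathcal A\}$. Grouping the coordinates of
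$\R^d$ into the pairs $(s_i,z_i)$, we see that $\Sigma$ contains the stated sums
for all $\mathbf a_i\in\mathcal N_1^n$.

Given $(t,t')\in[-\frac18,\frac18]^{J+1}$, choose a class whose height is within
$m^{-J}$ of $t'$. The corresponding points $a$ lie in a translate of $2m\Z^J$,
so one of them satisfies $|a/N-t|_\infty\le m/N=m^{-J}$. It belongs to
$\mathcal A$ when $m$ is large. Thus $\mathcal N=\mathcal N_1^n\cap B_{1/4}$ has
the required properties.
\end{proof}

\medskip
We now define the labels. Fix $\chi\in C_c^\infty(I)$, independent of $N$, with
$0\le\chi\le1$ and $\chi=1$ on $[-0.4,0.4]^J$. Put
\[
\psi_j(s)=\big(\cos(2\pi N^js_i),\ \sin(2\pi N^js_i),\
[\chi](N^js_i)\big)_{i\le n}\in\R^{(2J+1)n},
\]
where $\cos$ and $\sin$ act on each coordinate. For two given points $s,s'$ we
write
\[
d_j=|\psi_j(s)-\psi_j(s')|\le C.
\]

\begin{lemma}\label{labels}
(i) Let $F$ be a smooth $\Z^J$-periodic function $f$, or $F=[f]$ with
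$f\in C_c^\infty(I)$. Then
\[
|F(N^js_i)-F(N^js_i')|\le C\|f\|_{C^1}N\,d_{j-1}.
\]
In particular $d_j\le CNd_{j-1}$.

(ii) If $\max(d_{j-1},d_j)\le1/N$, then $d_j\le Cd_{j+1}/N$.
\end{lemma}

\begin{proof}
Let $\vartheta_j$ be the distance from $N^j(s-s')$ to $\Z^{Jn}$. Then
$4\vartheta_j\le d_j$ and $\vartheta_j\le N\vartheta_{j-1}$. This proves (i) for
periodic functions. For $f\in C_c^\infty(I)$, the relation $Z=NZ+\mathcal A$
gives
\begin{equation}\label{sharp}
[f](Nt)=[\chi](t)\,f^\sharp(t),\qquad
f^\sharp(t)=\sum_{p\in\Z^J}\sum_{a\in\mathcal A}f(N(t-p)-a).
\end{equation}
The function $f^\sharp$ is periodic, is bounded by $\|f\|_\infty$, and has
Lipschitz constant at most $CN\|f\|_{C^1}$. This proves (i).

Under the assumption of (ii) we have $\vartheta_{j-1},\vartheta_j\le1/(4N)$.
Hence $\vartheta_j=N\vartheta_{j-1}$ and $\vartheta_{j+1}=N\vartheta_j$. Apply
(\ref{sharp}) with $f=\chi$ at the points $t=N^{j-1}s_i$ and $t'=N^{j-1}s_i'$.
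Suppose that $\chi^\sharp$ does not vanish at both points. Then both lie in
$\Z^J+[-0.4,0.4]^J$, where $[\chi]$ takes only the values $0$ and $1$. Since
$d_{j-1}<1$, we get $[\chi](t)=[\chi](t')$. So in every case
\[
|[\chi](Nt)-[\chi](Nt')|\le CN\vartheta_{j-1}=C\vartheta_j.
\]
Therefore $d_j\le C\vartheta_j=C\vartheta_{j+1}/N\le Cd_{j+1}/N$.
\end{proof}

\medskip
The labels are switched on and off according to the distance $r>0$ from the
graph. Fix a smooth nondecreasing function $b$, equal to $0$ on $(-\infty,0]$
and to $1$ on $[1,\infty)$. Put
\[
q=\log_N(1/r),\qquad k=\lfloor q\rfloor,\qquad r_j=N^jr,\qquad
c_j=r_j^{\sigma}(1+r_j^2)^{-(1+\sigma)/2}.
\]
We have $r\partial_rq=-1/\log N$, and
\begin{equation}\label{cj}
\tfrac12\le\frac{c_j}{\min(r_j^\sigma,r_j^{-1})}\le1,\qquad
\frac{r\partial_rc_j}{c_j}=\sigma-(1+\sigma)\frac{r_j^2}{1+r_j^2}\in[-1,\sigma].
\end{equation}
Let $\kappa\in(0,1)$. For $i\in\Z/L\Z$ we define
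\begin{align*}
\gamma(s,r)&=\kappa^2\sum_jb(q-j)\,g_j(s),\\
\tau^i(s,r)&=\kappa\sum_{j\equiv i}\big(b(q-j+2)-b(q-j-2)\big)\,c_j\,\psi_j(s),\\
\bar\tau^i(s,r)&=\kappa\sum_{j\equiv i}b(q-j-2)\,c_j\,\psi_j(s),\\
\tau^*(s,r)&=D_s\gamma(s,r).
\end{align*}
These functions are smooth for $r>0$. It helps to keep in mind which levels are
present.
\begin{itemize}
\item The $\tau^i$ contain only the levels $k-2\le j\le k+2$, so each contains
at most one level. The levels $k-1,k,k+1$ have the full weight $\kappa c_j$.
\item The $\bar\tau^i$ contain the levels $j\le k-2$. Those with $j\le k-3$ have
full weight.
\item $\gamma$ contains the levels $j\le k$. Only the level $k$ contributes to
$r\partial_r\gamma$.
\end{itemize}

The $i$th component of $\gamma$ depends only on $s_i$ and $r$, so $\tau^*$ has
only $Jn$ nontrivial entries. By (\ref{numbers}) we can fix a linear injection
$\R^{(2J+1)n}\to\Sy(l_0)$ and regard each of the $2L+1$ vectors
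$\tau^i,\bar\tau^i,\tau^*$ as a matrix. Let $\tau(s,r)\in\Sy(l)$ be the block
diagonal matrix with these blocks. We collect the derivatives that we need in
\[
\mathcal T=\big(r^aD_s^a(r\partial_r)^e\tau\big)_{a+e\le2},\qquad
\mathcal S=r^{-1}\big(r\partial_r\gamma,\ (r\partial_r)^2\gamma\big).
\]
The next lemma says that the value of $\tau$ controls all of them.

\begin{lemma}\label{field}
Let $N$ be large.

(i) $\mathcal T$, $\mathcal S$ and their derivatives $rD_s$ and $r\partial_r$
are bounded by $C_N\kappa$. Moreover
$|\gamma(s,r)-\kappa^2g(s)|\le C_N\kappa^2r$.

(ii) Let $\Delta$ denote the difference between the values at $(s,r)$ and at
$(s',r)$. Then
\[
|\Delta\mathcal T|\le C_N|\Delta\tau|,\qquad
|\Delta\mathcal S|\le C_N\kappa|\Delta\tau|.
\]

(iii) There is a matrix $(\Delta\tau)'$, obtained by multiplying each block of
$\Delta\tau$ by a number in $[0,1+\sigma]$, such that
\[
|\Delta(\tau+r\partial_r\tau)-(\Delta\tau)'|
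\le\Big(\frac C{\log N}+C_N\kappa\Big)|\Delta\tau|.
\]
\end{lemma}

\begin{proof}
(i) Each derivative $rD_s$ produces a factor $r_j\le N^2$ in the term of level
$j$. The derivatives $(r\partial_r)^ec_j$, $e\le3$, are bounded by $Cc_j$, and
$\sum_{j\le k+2}c_j\le C$. This deals with $\tau^i$ and $\bar\tau^i$. The block
$\tau^*$ is bounded by $C_N\kappa^2$, by Lemma \ref{graph}(i). Its
$s$-derivatives give geometric series. The $r$-derivatives of $\tau^*$ and
$\gamma$ involve only the level $k$, for which $r\le N^{-k}\le Nr$. Finally
$|\gamma-\kappa^2g|\le\kappa^2\sum_{j\ge k}|g_j|\le C_N\kappa^2r$.

For (ii) and (iii), put $\Theta=\max_{j\le k+1}c_jd_j$. The maximum exists
because $c_j\to0$ as $j\to-\infty$. We first show that different levels cannot
cancel each other:
\begin{equation}\label{nocancel}
\kappa\Theta\le C|\Delta\tau|.
\end{equation}
Assume $\Theta>0$, and let $\Theta=c_id_i$. If $i\ge k-1$, then
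$|\Delta\tau^i|=\kappa\Theta$ and we are done. So let $i\le k-2$. By (\ref{cj}),
$c_j$ is comparable to $N^{-\sigma(q-j)}$ for $j\le k$, and it increases with
$j$ in this range when $N$ is large.

If $\max(d_{i-1},d_i)\le1/N$, Lemma \ref{labels}(ii) gives
$c_{i+1}d_{i+1}>c_id_i$, which is impossible. Hence
$\Theta\ge c_{i-1}/N\ge N^{-2}c_i$. As $\sigma L=3$, the earlier levels in the
class of $i$ satisfy
\[
\sum_{j\equiv i,\ j<i}c_jd_j\le CN^{-3}c_i\le C\Theta/N.
\]
For $i+L-1\le j\le k$ we have
\[
d_j\le\Theta/c_j\le Cc_i/c_j\le CN^{-\sigma(L-1)}\le1/N.
\]
So Lemma \ref{labels}(ii) gives $c_jd_j\le(C/N)^{k-j}\Theta$ for
$i+L\le j\le k$. Thus the later levels in the class of $i$ satisfy
\[
\sum_{j\equiv i,\ i<j\le k-2}c_jd_j\le C\Theta/N.
\]
If $i\le k-3$, these bounds give $|\Delta\bar\tau^i|\ge\kappa\Theta/2$. If
$i=k-2$, they give $|\Delta(\tau^i+\bar\tau^i)|\ge\kappa\Theta/2$. This proves
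(\ref{nocancel}).

We now go through the blocks. By Lemma \ref{labels}(i) and (\ref{cj}) we have
$c_{k+2}d_{k+2}\le C\Theta$. If $\tau^i$ contains the level $j$, it follows that
\[
\Delta(\tau^i+r\partial_r\tau^i)
=\Big(1+\frac{r\partial_rc_j}{c_j}\Big)\Delta\tau^i+O(\kappa\Theta/\log N),
\]
and the factor lies in $[0,1+\sigma]$. By Lemma \ref{labels}(i), the differences
of all the derivatives of $\tau^i$ which occur in $\mathcal T$ are at most
$C_N\kappa d_{j-1}\le C_N\kappa\Theta$.

In $\bar\tau^i$ we have $(r\partial_r)^ec_j=\sigma^ec_j+O(r_j^2c_j)$ for
$e=1,2$. Also $\sum_{j\le k-2}r_j^2\le CN^{-4}$, and the cutoff $b$ is
differentiated only at the level $k-2$. So
\[
\Delta\big((r\partial_r)^e\bar\tau^i\big)
=\sigma^e\Delta\bar\tau^i+O(\kappa\Theta/\log N),\qquad e=1,2.
\]
For (iii) we take the factor $1+\sigma$ in this block. If at least one
$s$-derivative is present, Lemma \ref{labels}(i) bounds the difference by
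\[
C_N\kappa\sum_{j\le k-2}r_jc_jd_{j-1}\le C_N\kappa\Theta.
\]

Finally consider $\tau^*$ and $\mathcal S$. The quantities containing an
$r$-derivative involve only the level $k$. Their differences are at most
$C_N\kappa^2d_{k-1}\le C_N\kappa^2\Theta$. For (iii) we take the factor $1$ in
the block $\tau^*$. The differences of $r^aD_s^a\tau^*$, $a=1,2$, are at most
\[
C_N\kappa^2\sum_{j\le k}r_jd_{j-1}
\le C_N\kappa^2\Theta\sum_{j\le k}r_j^{1-\sigma}\le C_N\kappa^2\Theta.
\]
Together with (\ref{nocancel}), these estimates prove (ii) and (iii).
\end{proof}

\section{A solution which is singular along the graph}

From now on $\rho(x)$ denotes the distance from $x$ to $\Sigma$.

\begin{proposition}\label{solution}
For every large $m$ there are $c>0$ and
$u\in C(\R^d)\cap C^\infty(\R^d\setminus\Sigma)$, vanishing on $\Sigma$, with
the following properties.

(i) Outside $\Sigma$, we have
$c\rho^{-\varepsilon}\le|D^2u|\le c^{-1}\rho^{-\varepsilon}$ and
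$|D^3u|\le c^{-1}\rho^{-1-\varepsilon}$.

(ii) Let $\mathcal M=\{D^2u(x):x\notin\Sigma\}\cup\{0\}$. Then
\[
\lambda_{\max}(M-M')\ge c|M-M'|\quad\text{for all }M,M'\in\mathcal M.
\]

(iii) There are vectors $e_1,\dots,e_4$ with sum zero such that, for all
$x\in\Sigma$ and $r>0$,
\[
u(x+re_i)\le-cr^{2-\varepsilon},\qquad u(x-re_i)\ge cr^{2-\varepsilon}.
\]
\end{proposition}

\begin{proof}
Apart from the value of $c$, these properties are invariant under invertible
linear changes of variables. So it suffices to prove them with the graph of
$\kappa^2g$ in place of $\Sigma$, and then to replace $u(s,z)$ by
$u(s,\kappa^2z)$. We choose first $N$ large and then $\kappa$ small. We write
$o(1)$ for any quantity bounded by $C/\log N+C_N\kappa$.

\emph{Step 1. Definition of $u$.} For $\zeta=(\xi,y)\in\R^n$ and $r=|\zeta|>0$
we set
\[
u^0(s,\zeta)=r^{-\delta}\Pi(\zeta)
+\tfrac12r^{-\varepsilon}\ip{\tilde\tau(s,r)y}y,\qquad
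\Psi(s,\zeta)=(s,\zeta+\gamma(s,r)).
\]
We also set $u^0(s,0)=0$ and $\gamma(s,0)=\kappa^2g(s)$. By Lemma
\ref{field}(i), $\gamma$ is Lipschitz with constant $o(1)$. So $\Psi$ is a
bi-Lipschitz map of $\R^d$ onto itself. It takes $\{\zeta=0\}$ onto the graph,
and it is a smooth diffeomorphism elsewhere. The distance from $\Psi(s,\zeta)$
to the graph is comparable to $r$. We define
\[
u=u^0\circ\Psi^{-1}.
\]
This function is continuous, since $|u^0|\le Cr^{2-\varepsilon}$.

For a fixed $e\in\R^n\setminus\{0\}$ and all $t>0$, Lemma \ref{field}(i) gives
\[
u(s,\kappa^2g(s)+te)=t^{2-\varepsilon}\big(|e|^{-\delta}\Pi(e)+o(1)\big).
\]
Take a unit vector $\xi_0$ and unit vectors $y_\pm$ with
$A(\xi_0)y_\pm=\pm y_\pm$. The four vectors $(\xi_0,\pm y_-)$ and
$(-\xi_0,\pm y_+)$ have sum zero, and $\Pi=-1/2$ at each of them. Since $\Pi$ is
odd, (iii) follows.

\emph{Step 2. The form of the Hessian.} By the chain rule,
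\[
D^2u\circ\Psi=(D\Psi)^{-\top}\Big(D^2u^0-\sum_a(\partial_au\circ\Psi)\,
D^2\Psi^a\Big)(D\Psi)^{-1}.
\]
The quantities $r^{\varepsilon-1}Du^0$, $r^\varepsilon D^2u^0$, $D\Psi$ and
$rD^2\Psi$ are smooth functions of $(\hat\zeta,\mathcal T,\mathcal S)$. Here we
use that $D_s\gamma$ is one of the blocks of $\tau$. Thus
\begin{equation}\label{hess}
D^2u(\Psi(s,\zeta))
=r^{-\varepsilon}\mathcal H\big(\hat\zeta,\mathcal T(s,r),\mathcal S(s,r)\big),
\end{equation}
where $\mathcal H$ is smooth for small $(\mathcal T,\mathcal S)$ and does not
depend on $N$ or $\kappa$. The upper bounds in (i) follow from Lemma
\ref{field}(i).

The $zz$-block $\mathcal H_{zz}$ can be computed with $s$ fixed. For
$\mathcal S=0$ it reduces to $r^\varepsilon D^2_\zeta u^0$. Let
$v=(v_\xi,v_y)\in\R^n$ be a unit vector orthogonal to $\zeta$, and let $\hat y$
be the $y$-component of $\hat\zeta$. Since $\ip{Dr}v=0$ and
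$\ip{(D^2r)v}v=1/r$, we get
\begin{equation}\label{zz}
\begin{split}
\ip{\mathcal H_{zz}(\hat\zeta,\mathcal T,0)v}v
={}&\ip{D^2\Pi(\hat\zeta)v}v-\delta\phi(\hat\zeta)+\ip{\tilde\tau v_y}{v_y}\\
&-\tfrac12\ip{(\delta\tilde\tau-\tilde\tau-r\partial_r\tilde\tau)\hat y}{\hat y}.
\end{split}
\end{equation}

We now replace $\zeta$ by the variable $\eta=r^{-\varepsilon}\hat\zeta$, which
also ranges over $\R^n\setminus\{0\}$. Let $\mathbf M(s,\eta)$ be the matrix
(\ref{hess}), and let $\mathbf M_0(\eta)=|\eta|\mathcal H(\hat\eta,0,0)$. Both
are set equal to zero at $\eta=0$. Then $\mathcal M$ is the range of
$\mathbf M$, and $\mathbf M_0$ is Lipschitz. By Lemma \ref{field}(i), the
function $\mathbf M(s,\cdot)-\mathbf M_0$ is Lipschitz with constant $o(1)$,
uniformly in $s$.

\emph{Step 3. Two Hessians.} Let $M=\mathbf M(s,\eta)$ and
$M'=\mathbf M(s',\eta')$. Let $r=|\eta|^{-1/\varepsilon}$, and use the notation
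of Lemma \ref{field} at this radius. Put
\[
\dot z=\eta-\eta',\qquad B=|\eta|\Delta\tau,\qquad B'=|\eta|(\Delta\tau)',
\]
with $B=B'=0$ if $\eta=0$. By Step 2,
\begin{equation}\label{split}
M-M'=\big(\mathbf M_0(\eta)-\mathbf M_0(\eta')\big)
+\big(\mathbf M(s,\eta)-\mathbf M(s',\eta)\big)+o(1)|\dot z|.
\end{equation}
Lemma \ref{field}(ii) therefore gives
\begin{equation}\label{upper}
|M-M'|\le C_N(|\dot z|+|B|).
\end{equation}

Let $\mathcal Q$ and $\lambda$ be as in Lemma \ref{cubic}. Since $\lambda$ is
the third eigenvalue, there is a unit vector $v\in\R^n$, orthogonal to $\eta$
and $\eta'$, with $\mathcal Q(v)\ge\lambda$. We evaluate the $zz$-block of
(\ref{split}) on $v$. In the second bracket we may set $\mathcal S=0$, at the
price of an error
\[
C|\eta|\big(|\Delta\mathcal S|+\sup|\mathcal S|\cdot|\Delta\mathcal T|\big)
=o(1)|B|.
\]
Then (\ref{zz}) and Lemma \ref{field}(iii) yield
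\[
\ip{(M-M')_{zz}v}v=\mathcal Q(v)-\delta\big(\phi(\eta)-\phi(\eta')\big)
-\tfrac12\ip{(\delta\tilde B-\tilde B')\hat y}{\hat y}+o(1)(|\dot z|+|B|).
\]
Put $\eta_t=\eta-t\dot z$ for $t\in[0,1]$, and let $\hat y_t$ be the
$y$-component of $\hat\eta_t$. We have
\[
\phi(\eta)-\phi(\eta')=\int_0^1\ip{D\phi(\hat\eta_t)}{\dot z}\,dt.
\]
If $\eta\ne0$, then $|\hat y_t-\hat y|\le2|\dot z|/|\eta|$ and
$|B|\le C_N\kappa|\eta|$. So replacing $\hat y$ by $\hat y_t$ costs only
$o(1)|\dot z|$. We apply (\ref{key}) at the points $\hat\eta_t$ and integrate in
$t$. This gives
\begin{equation}\label{lower}
\lambda_{\max}(M-M')\ge0.01\lambda-o(1)(|\dot z|+|B|)
\ge\tfrac1{400}(|\dot z|+|B|).
\end{equation}
Now (\ref{upper}) and (\ref{lower}) prove (ii). Taking $s'=s$ and $\eta'=0$ in
(\ref{lower}) gives the lower bound in (i).
\end{proof}

\section{A nonconvex function with an interior minimum}

We set $Q=B_{1/8}$. In this section we use only Lemma \ref{graph}(ii).

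\begin{proposition}\label{W}
For every large $m$ there is $W\in C(\bar Q)$ with the following properties.

(i) $W(0)<0$, and $W>0$ on $\partial Q$.

(ii) At each $x\in Q\setminus\Sigma$, the function $W$ is touched from above by
a smooth function $f$ such that
\[
1\le|D^2f(x)|\le C_N\rho(x)^{-\beta},\qquad
\lambda_{\min}(D^2f(x))\le-N^{-\beta}|D^2f(x)|.
\]

(iii) If $x\in Q$ and $e_1+\dots+e_4=0$, then
\[
\liminf_{r\downarrow0}\ r^{\beta-2}\sum_{i=1}^4\big(W(x+re_i)-W(x)\big)<\infty.
\]
\end{proposition}

\begin{proof}
Recall that $h=\sqrt d\,m^{-J}$, so that $hN=\sqrt d\,m\ge1$. Fix a smooth
function $\mathsf k$ on $\R^d$ with $\mathsf k(x)=|x|$ for $|x|\ge1/8$, and
$0\le\mathsf k\le1/8$ on $B_{1/8}$. Put
\[
\Xi(x)=10hN^{-1}\mathsf k(Nx)-|x|^2-20h^2.
\]
Then $\Xi<0$ for $|x|\le h$, $\Xi>0$ for $|x|=3h$, and $|\Xi|\le30h^2$ for
$|x|\le3h$. Also $|D^2\Xi|\le Cm$, and the radial second derivative of $\Xi$
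equals $-2$ for $|x|>1/(8N)$.

Let $p_j=N^{-j}$ and $H_j=2N^{\beta j}$. To each finite word $w$ in the alphabet
$\mathcal N$ we attach a point $x_w$, a closed ball $K_w$ and a smooth function
$f_w$. For the empty word we take $x_\emptyset=0$ and $f_\emptyset(x)=|x|^2$. If
$w$ has length $j$ and $\mathbf a\in\mathcal N$, we set
\[
K_w=\bar B(x_w,3hNp_j),\qquad x_{w\mathbf a}=x_w+p_j\mathbf a,
\]
\[
f_{w\mathbf a}(x)=f_w(x)+H_jp_j^2\,\Xi\Big(\frac{x-x_{w\mathbf a}}{p_j}\Big).
\]
All the points $x_w$ lie on $\Sigma$. For large $m$ we have $3h\le1/4$, so
\[
K_{w\mathbf a}\subset\bar B(x_w,p_j/2)\subset\bar B(x_w,3p_j)\subset K_w.
\]
By (\ref{numbers}), $1+Cm\le N^\beta$ for large $m$. Hence $|D^2f_w|\le H_j$, by
induction. We define
\[
W(x)=\inf\{f_w(x):\ x\in K_w\},
\]
and we let $W_j$ be the same infimum over the words of length at most $j$.

On $\partial K_{w\mathbf a}$ we have $f_{w\mathbf a}>f_w$. So whenever one of
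these infima is attained at a word $w$, the point $x$ is interior to $K_w$. It
follows that each $W_j$ is continuous on $\bar Q$. If $w'$ extends a word $w$ of
length $j$, then
\begin{equation}\label{tail}
|f_{w'}-f_w|\le30h^2\sum_{i\ge j}H_ip_i^2\le60h^2H_jp_j^2\quad\text{on }K_{w'}.
\end{equation}
Thus $W_j\to W$ uniformly, and $|W(x)-|x|^2|\le120h^2$. In particular $W$ is
continuous, and $W>0$ on $\partial Q$ for large $m$.

Suppose that $w$ has length $j$ and $|x-x_w|\le p_j/8$. By Lemma
\ref{graph}(ii) there is $\mathbf a$ with $|x-x_{w\mathbf a}|\le hp_j$. Then
$f_{w\mathbf a}(x)<f_w(x)$, and so $W(x)<f_w(x)$. For the empty word and $x=0$
this gives $W(0)<0$, which completes (i).

Let $x\in Q\setminus\Sigma$. Only finitely many balls $K_w$ contain $x$, so the
infimum is attained at a word $w$, of length $j$ say. Then $f=f_w$ touches $W$
from above at $x$. By the previous paragraph $|x-x_w|>p_j/8$, and in particular
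$j\ge1$. The second derivative of $f$ at $x$ in the direction of $x-x_w$ is
therefore at most $H_{j-1}-2H_{j-1}=-H_{j-1}$. On the other hand
$|D^2f|\le H_j=N^\beta H_{j-1}$, and $\rho(x)\le|x-x_w|\le p_{j-1}$. This proves
(ii).

If the infimum defining $W(x)$ is attained, then $W$ is touched from above at
$x$ by a smooth function, and (iii) is clear. Otherwise, for each $j$ there is a
word $w'$ of length greater than $j$ with $x\in K_{w'}$ and
$f_{w'}(x)\le W(x)+H_jp_j^2$. Let $w$ be its initial segment of length $j$. Then
$\bar B(x,p_j)\subset K_w$, and $f_w(x)\le W(x)+CH_jp_j^2$ by (\ref{tail}). Take
$r=p_j/(1+\max|e_i|)$. Since the $e_i$ have sum zero,
\[
\sum_i\big(W(x+re_i)-W(x)\big)
\le\sum_i\big(f_w(x+re_i)-f_w(x)\big)+CH_jp_j^2\le Cp_j^{2-\beta}.
\]
Letting $j\to\infty$ we obtain (iii).
\end{proof}

\section{Failure of the comparison principle}

We fix $m$ so that Propositions \ref{solution} and \ref{W} both hold. From now
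on constants may depend on $m$. If $\lambda_{\min}(X)\le-c'|X|$, then
$\mathcal P^-(X)\le(d-\mu c')|X|$. So we can choose $\mu$ so large that
\begin{equation}\label{mu}
\mathcal P^-(M-M')\le-|M-M'|,\qquad\mathcal P^-(D^2f(x))\le-1,
\end{equation}
for all $M,M'\in\mathcal M$ and all $f,x$ as in Proposition \ref{W}(ii). Define
\[
G_0(X)=\inf_{M\in\mathcal M}\mathcal P^+(X-M).
\]
By (\ref{mu}), $G_0=0$ on $\mathcal M$. In particular $G_0$ is finite and
$G_0(0)=0$, and we have
\begin{equation}\label{G0}
\mathcal P^-(Y)\le G_0(X+Y)-G_0(X)\le\mathcal P^+(Y).
\end{equation}
For $x\in B_{1/2}$ we have $\rho(x)\le1/2$. For these $x$ we define the
generator by
\begin{equation}\label{G}
G(x,X)=\max\Big\{\mathcal P^-\big(X-D^2u(x)\big),\
G_0(X)-\tfrac12\rho(x)^{1/2}|X|\Big\}
\end{equation}
if $x\notin\Sigma$, and by $G(x,X)=G_0(X)$ if $x\in\Sigma$.

\begin{lemma}\label{gen}
$G$ satisfies \textbf{(H1)}, and \textbf{(H2)} with $\alpha=1/3$, on $B_{1/2}$.
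\end{lemma}

\begin{proof}
When $Y\ge0$ is added to $X$, each of the two expressions in (\ref{G}) increases
by an amount between $\frac12\tr Y$ and $(\mu+\frac12)\tr Y$. By (\ref{G0}), the
first expression is at most $G_0(X)-G_0(D^2u(x))=G_0(X)$. Hence
\begin{equation}\label{sandwich}
G_0(X)-\tfrac12\rho(x)^{1/2}|X|\le G(x,X)\le G_0(X).
\end{equation}
In particular $G(x,0)=0$, and \textbf{(H1)} holds.

Put $t=|x-x'|\le1$ and $\rho=\rho(x)$. By symmetry it suffices to bound
$G(x,X)-G(x',X)$ from above. If $\rho\le2t^{2/3}$, then (\ref{sandwich}) gives
the bound $\frac12(\rho+t)^{1/2}|X|\le t^{1/3}|X|$.

Now let $\rho>2t^{2/3}$. Then the segment from $x$ to $x'$ stays at distance at
least $\rho/2$ from $\Sigma$. If the maximum defining $G(x,X)$ is given by the
second expression, we get the bound $\frac12t^{1/2}|X|$. If it is given by the
first one, then by (\ref{mu}),
\[
\mathcal P^+(X)-|D^2u(x)|\ge\mathcal P^-(X-D^2u(x))
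\ge\mathcal P^-(X)-\tfrac12|X|.
\]
So $\rho^{-\varepsilon}\le C|X|$, by Proposition \ref{solution}(i). Therefore
\begin{align*}
G(x,X)-G(x',X)&\le C|D^2u(x)-D^2u(x')|\\
&\le Ct\rho^{-1-\varepsilon}\le Ct\rho^{-1}|X|\le Ct^{1/3}|X|.
\end{align*}
\end{proof}

\medskip
To pass from (i) to (ii) and (iii) of the theorem, we use the following
classical facts. Let $H$ satisfy \textbf{(H1)} and \textbf{(H2)} with
$\alpha=1$. Then the comparison principle holds for continuous viscosity sub-
and supersolutions of $H(x,D^2u)=0$ in $Q$, and of $\partial_tU+H(x,D^2U)=0$ in
$(0,T)\times Q$. For smooth data on $\partial Q$, respectively on the lateral
and terminal boundary, these problems have viscosity solutions ([IL1990],
[CIL1992], [CKLS1999]). The solutions have a bound and a modulus of continuity,
up to the boundary, which depend only on $\nu$, the domain and the data
([CC1995], [Wang1992], [CKLS1999]).

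\medskip
\begin{proof}[Proof of Theorem \ref{main}]
(i) Outside $\Sigma$ we have $G(x,D^2u(x))=0$ in the classical sense, by
(\ref{G}). Let $x\in\Sigma$. Every $C^2$ function $\varphi$ satisfies
\[
\sum_i\big(\varphi(x\pm re_i)-\varphi(x)\big)=O(r^2).
\]
By Proposition \ref{solution}(iii), no such function touches $u$ at $x$, from
above or from below. So $u$ is a viscosity solution of (\ref{E}).

Let $v=u+c_0W$, where $c_0>0$ is small. Then $u<v$ on $\partial Q$ and
$u(0)>v(0)$. At a point $x\in Q\cap\Sigma$, Propositions \ref{solution}(iii) and
\ref{W}(iii) give, along a sequence $r\downarrow0$,
\[
\sum_i\big(v(x+re_i)-v(x)\big)\le-4cr^{2-\varepsilon}+C'r^{2-\beta}.
\]
As $\beta<\varepsilon$, no $C^2$ function touches $v$ from below at $x$.

Suppose that $\varphi$ touches $v$ from below at $x\in Q\setminus\Sigma$. Take
$f$ from Proposition \ref{W}(ii). Then
\[
D^2\varphi(x)\le X:=D^2u(x)+c_0D^2f(x).
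\]
For this $X$ the first expression in (\ref{G}) is at most $-c_0$, by (\ref{mu}).
For the second one we use (\ref{G0}) and $\varepsilon-\frac12=\beta$:
\begin{align*}
G_0(X)-\tfrac12\rho^{1/2}|X|
&\le Cc_0\rho^{-\beta}
-\tfrac12\rho^{1/2}\big(c\rho^{-\varepsilon}-Cc_0\rho^{-\beta}\big)\\
&\le\big(2Cc_0-\tfrac c2\big)\rho^{-\beta}\le-c_0,
\end{align*}
provided that $c_0$ is small. Thus $G(x,D^2\varphi(x))\le-c_0$.

(ii) Let $G_k$ be the mollification of $G$ in $x$ at scale $1/k$, and put
\[
G_k^\pm(x,X)=G_k(x,X)\pm Ck^{-1/3}|X|.
\]
Here $C$ is chosen so that $G_k^-\le G\le G_k^+$ on $\bar Q\times\Sy(d)$. For
large $k$ these generators satisfy \textbf{(H1)} with a common $\nu$, and
\textbf{(H2)} with $\alpha=1$. They converge to $G$ locally uniformly.

Choose a smooth $\Phi$ with $u<\Phi<v$ on $\partial Q$. Let $u_k^\pm$ be the
solutions for $G_k^\pm$ with boundary values $\Phi$. The function $u$ is a
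subsolution for $G_k^+$, and $v$ is a supersolution for $G_k^-$. So $u\le u_k^+$
and $u_k^-\le v$. Along a subsequence, $u_k^\pm$ converge uniformly to functions
$u^\pm$. By stability, these are viscosity solutions of (\ref{E}) with boundary
values $\Phi$. They are different, because
\[
u^-(0)\le v(0)<u(0)\le u^+(0).
\]

(iii) Let $m_0=\max_{\bar Q}(u-v)>0$, attained at $x_0\in Q$. Let
$c_1=\min(c_0,m_0/T)$, and
\[
\bar V(t,x)=v(x)+m_0-c_1(T-t).
\]
By (i), $u$ is a solution and $\bar V$ is a supersolution of
$\partial_tU+G(x,D^2U)=0$. We have $u\le\bar V$ for $t=T$ and for
$x\in\partial Q$, whereas $\bar V(0,x_0)=u(x_0)-c_1T$.

Choose a smooth $\Phi$ with $u\le\Phi\le u+c_1T/2$ on $\bar Q$. Solve the
parabolic problems for $G_k^\pm$ with lateral and terminal values $\Phi$, and
pass to the limit as in (ii). We obtain continuous viscosity solutions
$\bar U^\pm$ for $G$, with the same data, such that $\bar U^+\ge u$ and
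$\bar U^-\le\bar V+c_1T/2$. Hence
\[
\bar U^-(0,x_0)\le u(x_0)-c_1T/2<\bar U^+(0,x_0).
\]
By Lemma \ref{state}, the functionals
$U^\pm(\omega_t)=\bar U^\pm(t,\omega(t))$ are two different viscosity solutions
of (\ref{P}).
\end{proof}

\begin{remark}
The comparison theorem of [Peng2012] for smooth solutions needs no regularity of
the generator with respect to the path. Theorem \ref{main} shows that it has no
counterpart for viscosity solutions, even if the generator is nondegenerate, is
H\"older continuous, and depends on the path only through its current position.
The proof also shows that the solution cannot be defined by regularization,
since two sequences of Lipschitz generators converging to $G$ lead to different
limits.
\end{remark}

\begin{remark}
The dimension in the example is about $2.5\cdot10^9$, and we have not tried to
reduce it. The note leaves open the problem in low dimensions, and the exact
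critical exponent, which lies between $1/3$ and $1/2$. It does not treat
generators which are positively homogeneous in $X$. Nor does it treat the notion
of solution of [EKTZ2014] and [ETZ2016], where tangency is understood in the
mean.
\end{remark}

\end{document}
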